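\documentclass[reqno,11pt]{amsproc}
\usepackage{amssymb,amsmath,mathtools,enumitem}
\usepackage[left=2.8cm,right=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\CCZ}{\mathrm{CCZ}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\CNOT}{\mathrm{CNOT}}
\DeclareMathOperator{\Stab}{\mathsf{Stab}}
\DeclareMathOperator{\hgt}{\mathsf{ht}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\diag}{diag}
\newcommand{\newterm}[1]{\textbf{#1}}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
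\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{topsep=6pt,itemsep=6pt}
\setlist[itemize]{topsep=6pt,itemsep=6pt}

\begin{document}

\title{Asymptotic and catalytic conversion\\ between $T$ states and $\CCZ$ states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One Toffoli gate can be implemented with four $T$ gates. Can many Toffoli gates be implemented more cheaply, using ancillas, adaptive measurements and catalysts? In the other direction, can a $\CCZ$ state be made to yield more than two $T$ states?

We show that the answer is no in both cases. Two linear inequalities characterize all exact catalytic and asymptotic conversions between collections of $T$ states and $\CCZ$ states. It follows that $n$ disjoint Toffoli gates have $T$-count exactly $4n$, and that addition of $n$-bit integers has $T$-count exactly $4n-4$. The proof compares three $2$-adic norms related to the Barnes--Wall lattice.
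\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper determines the exchange rates between the two standard magic states of fault-tolerant quantum computation, $\ket{T} = T\ket{+}$ and $\ket{\CCZ} = \CCZ\,\ket{+}^{\otimes 3}$. Writing $\psi \to \varphi$ if some stabilizer protocol turns $\psi$ into $\varphi$, exactly and with probability one, we prove:

\begin{thm}\label{main}
For $a,b,c,d \in \N$, consider the states
\[
	\psi = \ket{T}^{\otimes a} \otimes \ket{\CCZ}^{\otimes b}, \qquad \varphi = \ket{T}^{\otimes c} \otimes \ket{\CCZ}^{\otimes d}.
\]
Then the following are equivalent:
\begin{enumerate}[label=(\roman*)]
	\item\label{main_ineq} We have
	\begin{align}
		a + 2b &\,\ge\, c + 2d, \label{ineq2}\\
		a + 4b &\,\ge\, c + 4d. \label{ineq4}
	\end{align}
	\item\label{main_cat} \newterm{Catalytic}: some pure or mixed state $\eta$ on finitely many qubits satisfies
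	\[
		\psi \otimes \eta \,\to\, \varphi \otimes \eta.
	\]
	\item\label{main_asymp} \newterm{Asymptotic}: some sequence $m_k = o(k)$ satisfies
	\[
		\psi^{\otimes k} \otimes \ket{T}^{\otimes m_k} \,\to\, \varphi^{\otimes k} \qquad \forall k \ge 1.
	\]
\end{enumerate}
If these conditions hold, then one can take $\eta = \ket{T}$ and $m_k = 1$.
\end{thm}

Here a \newterm{stabilizer protocol} is a finite decision tree whose steps append qubits in the state $\ket{0}$, apply Clifford unitaries, measure Pauli operators, flip classical coins or discard qubits. Each step may depend on all earlier outcomes. We place no restriction on the number of ancillas or on the probabilities of the measurement outcomes.

That the inequalities are sufficient is a consequence of the known conversions
\begin{equation}\label{known}
	\ket{T}^{\otimes 4} \to \ket{\CCZ}, \qquad \ket{\CCZ} \otimes \ket{T} \to \ket{T}^{\otimes 3},
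\end{equation}
for which see Jones~\cite{jones} and Gidney and Fowler~\cite{GF}. The content of the theorem is that neither can be improved, however many copies are processed together.

\begin{rem}
The problem of determining these two rates was studied by Beverland, Campbell, Howard and Kliuchnikov~\cite{BCHK}, who left a gap in each direction. The strongest earlier results that we know of are as follows.
\begin{enumerate}
	\item For the number of $T$ states needed per $\CCZ$ state, the stabilizer nullity gives the lower bound $3$ and the stabilizer extent gives $3.63\ldots$~\cite{BCHK}. The stabilizer $2$-R\'enyi entropy, shown to be monotone by Leone and Bittel~\cite{LB}, gives
	\[
		\frac{5 - \log_2 11}{2 - \log_2 3} = 3.71\ldots;
	\]
	see also~\cite{zhu,mazumder} for the version for gates. Balada Gaggioli and Mare\v{c}ek~\cite{BGM} showed by exhaustive search that two $\CCZ$ states need eight $T$ states, even with postselection. Mazumder~\cite{mazumder} proved that $n$ disjoint $\CCZ$ gates cost exactly $6n+1$ in the more restrictive model without Hadamard gates and measurements.
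	\item For the number of $T$ states obtainable per $\CCZ$ state, the nullity gives the upper bound $3$. The dyadic monotone of~\cite{BCHK} gives $2$, but only for protocols whose measurement outcomes have probability $1/2$, and only for a restricted class of catalysts.
\end{enumerate}
\end{rem}

After recalling some facts on stabilizer protocols in Section~\ref{sec_back}, we develop our main tool in Section~\ref{sec_norms}. This is a comparison of $2$-adic norms, and it is responsible for~\eqref{ineq4}. The easier inequality~\eqref{ineq2} comes from a height function, treated in Section~\ref{sec_height}, which extends a monotone of Kalra and Sinha~\cite{KS}. The two are combined in Section~\ref{sec_proof}. Section~\ref{sec_gates} translates the result from states to gates, and shows in particular that Gidney's adder~\cite{gidney} has the smallest possible $T$-count.

Our proofs select one branch of the protocol, and that branch may have small probability. This leaves the following open.

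\begin{prob}
Are $4n$ copies of $\ket{T}$ still needed for $n$ copies of $\ket{\CCZ}$ if the protocol only has to succeed with nonzero probability? What is the rate if a vanishing error is allowed?
\end{prob}

For the first question, Proposition~\ref{post} gives the lower bound $10n/3$.

\section{Background: Stabilizer protocols and code projections}
\label{sec_back}

We identify vectors on $N$ qubits with functions $f : \{0,1\}^N \to \C$, and states with nonzero vectors up to scalars. With $\zeta \coloneqq e^{i\pi/4}$ and $T = \diag(1,\zeta)$, the states $\ket{+}$, $\ket{0}$, $\ket{T}$ and $\ket{\CCZ}$ are represented by
\[
	1, \qquad 1 - x, \qquad \tau \coloneqq \zeta^x = 1 + (\zeta - 1)x, \qquad \gamma \coloneqq 1 - 2x_1x_2x_3.
\]
Let $\Cl_N$ be the group generated by the gates
\[
	X, \qquad S = \diag(1,i), \qquad \CZ, \qquad \CNOT, \qquad H \coloneqq \frac{1}{1+i}\begin{pmatrix} 1 & 1 \\ 1 & -1 \end{pmatrix}.
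\]
It contains the Pauli group, its matrices have entries in $\Z[i,\frac12]$, and it contains every Clifford unitary up to a phase. Products of the first four types of gates are called \newterm{Hadamard-free}. We will use the Bruhat decomposition in the following form.

\begin{thm}[\cite{BM}]\label{bruhat}
Every Clifford unitary on $N$ qubits is a scalar multiple of $F' H_1 \cdots H_h F$ for some $0 \le h \le N$ and Hadamard-free $F$ and $F'$, where $H_j$ denotes $H$ on the $j$-th qubit.
\end{thm}

A \newterm{stabilizer group} is an abelian group $G$ of Hermitian Pauli operators with $-1 \notin G$. We write $\Pi_G$ for the projector onto its fixed space, $r_Z$ for the rank of its subgroup of diagonal elements, and $r_X + r_Z$ for the rank of $G$. The Pauli operators fixing a nonzero vector $f$ form a stabilizer group $\Stab(f)$. Its order is Clifford invariant and multiplicative under tensor products, and $\Stab(\gamma)$ is trivial~\cite[Section~2.1]{BCHK}.

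\begin{defn}
A nonzero vector $f$ \newterm{encodes} $\varphi$ if, after appending suitable numbers of qubits in the state $\ket{0}$ to each, some Clifford unitary takes $\varphi$ to a multiple of $f$.
\end{defn}

The next two lemmas are standard in substance. We prove them because we need their precise form.

\begin{lem}\label{normal}
Let $\varphi$ be a state on $\ell$ qubits with trivial stabilizer, and let $f$ on $N$ qubits encode $\varphi$. Then the ranks of $\Stab(f)$ satisfy $r_X + r_Z = N - \ell$, and there are a Hadamard-free $F$ and $C \in \Cl_\ell$ with
\[
	Ff \,\propto\, \ket{+}^{\otimes r_X} \otimes \ket{0}^{\otimes r_Z} \otimes C\varphi.
\]
\end{lem}

\begin{proof}
The first claim follows by comparing orders of stabilizers. Suppose that $G \coloneqq \Stab(f)$ contains a non-diagonal element $P$. Conjugating by $\CNOT$ gates, we can arrange that $P$ flips only the first qubit. Conjugating further by $\CZ$ gates and a power of $S$ makes $P = X_1$. Then $G$ is generated by $X_1$ and a stabilizer group on the other qubits, and we repeat the procedure with the latter. Once only diagonal elements are left, $\CNOT$ and $X$ gates turn a basis of them into single-qubit $Z$ operators. Hadamard-free operators are monomial matrices, so conjugation by them does not change $r_Z$. This gives
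\[
	Ff = \ket{+}^{\otimes r_X} \otimes \ket{0}^{\otimes r_Z} \otimes \varphi',
\]
where $\varphi'$ is a vector on $\ell$ qubits with trivial stabilizer.

Some Clifford unitary now takes $\varphi \otimes \ket{0\cdots0}$ to a multiple of $\varphi' \otimes \ket{0 \cdots 0}$. It normalizes their common stabilizer, which is generated by the $Z$ operators on the appended qubits. It therefore preserves the subspace $\C^{2^\ell} \otimes \ket{0 \cdots 0}$, and normalizes the group of Pauli operators commuting with that stabilizer. These restrict to the Pauli group of the subspace, so the unitary restricts to a Clifford unitary on $\ell$ qubits.
\end{proof}

A protocol with a pure target $\varphi$ can be simplified as follows. Fix the outcomes of all coins, and append all ancillas at the start. Instead of discarding a qubit, measure it in the computational basis at the very end and reset it to $\ket{0}$. Since a pure state is not a nontrivial mixture, every branch of nonzero probability that refines a branch with output $\varphi$ then ends in $\varphi \otimes \ket{0 \cdots 0}$. We assume throughout that protocols have this form, so that they consist only of elements of the Clifford group and Pauli measurements.

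The following is the reduction to Pauli-based computation of Bravyi, Smith and Smolin~\cite{BSS}; compare also the canonical form in~\cite{BCHK}.

\begin{lem}\label{branches}
Let $\psi$ and $\varphi$ be nonzero vectors.
\begin{enumerate}[label=(\alph*)]
	\item\label{one_branch} If some branch of a protocol turns $\psi$ into $\varphi$ with nonzero probability, then there is a vector $f$ which encodes $\varphi$ and satisfies $f = \Pi_{\Stab(f)} \psi$.
	\item\label{all_branches} If $\psi \to \varphi$, then $\psi$ is a finite sum of such vectors $f$.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that at every node reached with nonzero probability, the state is
\[
	C\big(\Pi_G \psi \otimes \ket{0 \cdots 0}\big)
\]
for a Clifford unitary $C$ and a stabilizer group $G$ on the input qubits. At the root, both are trivial, and a Clifford gate changes only $C$. If $CPC^{-1}$ is measured, then there are two cases.
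\begin{itemize}
	\item $P$ anticommutes with some $Q$ in the group generated by $G$ and the $Z$ operators on the ancillas. Then $(1 \pm P)/2$ acts on $\Pi_G\psi \otimes \ket{0 \cdots 0}$ in the same way as $(Q \pm P)/2$, which is a nonzero multiple of a Clifford unitary. So both outcomes occur, and only $C$ changes.
	\item Otherwise, $P$ acts on this vector as a Pauli operator $P_0$ on the input qubits which commutes with $G$. The two outcomes replace $\Pi_G$ by $\Pi_G (1 \pm P_0)/2$. Each of these is either zero or the projector of a stabilizer group, and their sum is $\Pi_G$.
\end{itemize}
This proves the claim. At a leaf with output $\varphi$, the vector $f \coloneqq \Pi_G \psi$ encodes $\varphi$. Since $G \subseteq \Stab(f)$, we have $\Pi_{\Stab(f)} \psi = \Pi_{\Stab(f)} \Pi_G \psi = f$, which gives~\ref{one_branch}.

For~\ref{all_branches}, descend the tree following only the outcome $+1$ in the first case, and all outcomes of nonzero probability in the second. The sum of the vectors $\Pi_G \psi$ over the current nodes never changes, so the sum over the leaves reached is $\psi$.
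\end{proof}

\section{The $2$-adic norms of a state}
\label{sec_norms}

Fix an extension $v : \C \to \R \cup \{\infty\}$ of the $2$-adic valuation, with $v(2) = 1$. Roots of unity have valuation $0$, and
\[
	v(1 \pm i) = \tfrac12, \qquad v(\zeta^{\pm 1} - 1) = \tfrac14.
\]
Every function on $\{0,1\}^N$ has a unique expansion $f = \sum_A f_A x^A$, where $A \subseteq \{1,\ldots,N\}$ and $x^A = \prod_{j \in A} x_j$. For $0 \le t \le \frac12$, we put
\begin{equation}\label{wt}
	w_t(f) \,\coloneqq\, \min_A \big( v(f_A) - t|A| \big).
\end{equation}
This is a non-Archimedean norm written additively. Directly from the definition,
\begin{gather*}
	w_t(\lambda f) = v(\lambda) + w_t(f), \qquad w_t(f + g) \ge \min\{w_t(f), w_t(g)\},\\
	w_t(f \otimes g) = w_t(f) + w_t(g), \qquad w_t(fg) \ge w_t(f) + w_t(g),
\end{gather*}
where $fg$ is the pointwise product. If $g$ and $g'$ do not depend on $x_j$, then
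\begin{equation}\label{split}
	w_t(g + x_j g') = \min\{ w_t(g),\, w_t(g') - t \}.
\end{equation}
In particular, setting a variable equal to $1$ does not decrease $w_t$.

\begin{lem}\label{invariance}
\begin{enumerate}[label=(\alph*)]
	\item\label{inv_free} Hadamard-free operators preserve $w_t$ for all $0 \le t \le \frac12$.
	\item\label{inv_cliff} All elements of $\Cl_N$ preserve $w_{1/2}$.
	\item\label{inv_proj} For every Hermitian Pauli operator $P$, we have $w_{1/2}((1+P)f) \ge w_{1/2}(f) + \frac12$.
\end{enumerate}
\end{lem}

\begin{proof}
The generators have finite order, so for~\ref{inv_free} and~\ref{inv_cliff} it suffices to show that they do not decrease the respective $w_t$. The gates $S$ and $\CZ$ multiply by $1 + (i-1)x_j$ and $1 - 2x_jx_l$, both of which have $w_t = 0$. The gates $X$ and $\CNOT$ substitute $1 - x_j$ or $x_j + x_l - 2x_jx_l$ for $x_j$. Both of these have $w_t = -t$, so the image of $x^A$ has $w_t \ge -t|A|$. This proves~\ref{inv_free}. For $g$ and $g'$ independent of $x_j$, we have
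\begin{equation}\label{hadamard}
	H_j(g + x_j g') = \frac{2g + g'}{1+i} - x_j\, \frac{2g + 2g'}{1+i},
\end{equation}
and~\ref{inv_cliff} follows by~\eqref{split}. Finally,~\ref{inv_proj} is trivial for $P = \pm 1$. Otherwise we may assume $P = Z_1$ by~\ref{inv_cliff}, and then $1 + P$ is multiplication by $2(1 - x_1)$.
\end{proof}

Besides $w_{1/2}$ and $w_{1/4}$, we need a third norm, namely the translate of $w_{1/2}$ by $T$ gates:
\[
	w'(f) \,\coloneqq\, w_{1/2}(U^{-1} f), \qquad U \coloneqq T^{\otimes N}.
\]
Its two relevant properties are that code projections change it in a controlled way, and that $w_{1/4}$ lies halfway between $w_{1/2}$ and $w'$.

\begin{lem}\label{projection}
For every stabilizer group $G$,
\[
	w'(\Pi_G f) \,\ge\, w'(f) - \frac{r_Z}{2} - r_X.
\]
\end{lem}

\begin{proof}
The projector $\Pi_G$ is a product of $r_X + r_Z$ factors $(1+P)/2$, of which $r_Z$ are diagonal. A diagonal factor commutes with $U$, so it decreases $w'$ by at most $\frac12$ by Lemma~\ref{invariance}\ref{inv_proj}. For arbitrary $P$, the identity $T^{-1} X T = \zeta^{-1} X S$ shows that $U^{-1} P U$ is a root of unity times a Hadamard-free operator. Hence $w'(Pf) = w'(f)$, and $(1+P)/2$ decreases $w'$ by at most $v(2) = 1$.
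\end{proof}

\begin{lem}\label{midpoint}
For every nonzero $f$ on $N$ qubits,
\[
	2\, w_{1/4}(f) \,\ge\, w_{1/2}(f) + w'(f) + \frac{N}{4}.
\]
\end{lem}

\begin{proof}
Put $\tau_j \coloneqq \zeta^{x_j}$ and expand $f = \sum_A c_A \tau^A$, where $\tau^A = \prod_{j \in A} \tau_j$. For $\frac14 \le t \le \frac12$ and $g,g'$ independent of $x_j$, equation~\eqref{split} gives
\begin{align*}
	w_t(g + \tau_j g') &= \min\big\{ w_t(g + g'),\, w_t(g') - (t - \tfrac14) \big\}\\
	&= \min\big\{ w_t(g),\, w_t(g') - (t - \tfrac14) \big\},
\end{align*}
where the second step is the ultrametric inequality together with $t \ge \frac14$. By induction on $N$,
\[
	w_t(f) = \min_A \big( v(c_A) - (t - \tfrac14)|A| \big).
\]
The same argument applies with $\zeta^{-1}$ in place of $\zeta$, and $U^{-1} f = \sum_A c_A \prod_{j \notin A} \tau_j^{-1}$. Choosing $A$ with $v(c_A)$ minimal, we therefore get
\[
	w_{1/4}(f) = v(c_A), \qquad w_{1/2}(f) \le v(c_A) - \frac{|A|}{4}, \qquad w'(f) \le v(c_A) - \frac{N - |A|}{4}.
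\]
Adding the two inequalities proves the claim.
\end{proof}

\begin{defn}
The \newterm{defect} of a nonzero vector $f$ on $N$ qubits is
\[
	\kappa(f) \,\coloneqq\, N - 4\big( w_{1/4}(f) - w_{1/2}(f) \big).
\]
\end{defn}

The defect is invariant under scalars and Hadamard-free operators, and it is additive under tensor products. We have
\[
	\kappa(\ket{0}) = 0, \qquad \kappa(\ket{+}) = 1, \qquad \kappa(\tau) = 0, \qquad \kappa(\gamma) = 1.
\]
So $\kappa$ is not Clifford invariant. Nevertheless, no Clifford unitary can lower the defect of a collection of $\CCZ$ states.

\begin{prop}\label{ccz_defect}
For every $C \in \Cl_{3n}$, we have $\kappa(C \gamma^{\otimes n}) \ge n$.
\end{prop}

\begin{proof}
Put $N = 3n$. By Theorem~\ref{bruhat}, it suffices to consider
\[
	f = H_1 \cdots H_h\, g, \qquad g = F \gamma^{\otimes n},
\]
with $F$ Hadamard-free. Since $w_{1/2}(\gamma) = -\frac12$, Lemma~\ref{invariance} gives $w_{1/2}(f) = -n/2$, and so $\kappa(f) = n - 4\,w_{1/4}(f)$. We need to prove that $w_{1/4}(f) \le 0$. This takes four steps.

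\begin{itemize}
	\item \emph{Reduction to characteristic two.} Let $\theta \coloneqq \sqrt[3]{2}$, and let $\Bbbk$ be the residue field of $v$, which has characteristic two. The functions with $w_{1/3} \ge 0$ are the sums $\sum_A a_A \theta^{|A|} x^A$ with all $v(a_A) \ge 0$. Since $(\theta x_j)^2 = \theta \cdot \theta x_j$, reducing the $a_A$ and sending $\theta x_j \mapsto y_j$ defines a ring homomorphism $p \mapsto \bar p$ from these functions to
	\[
		E \,\coloneqq\, \Bbbk[y_1,\ldots,y_N] \big/ (y_1^2, \ldots, y_N^2).
	\]
	The multipliers $1 + (i-1)x_j$ and $1 - 2x_jx_l$ of $S$ and $\CZ$ reduce to $1$. The functions $\theta(1 - x_j)$ and $\theta(x_j + x_l - 2x_jx_l)$ reduce to $y_j$ and $y_j + y_l$. Hence $F$ acts on reductions by a linear substitution $\sigma : y_l \mapsto \sum_j M_{lj} y_j$, where $M$ is an invertible matrix over $\F_2$. It follows that
	\[
		\bar g = \sigma(\Gamma), \qquad \Gamma \,\coloneqq\, \prod_{j=1}^n (1 + y_{3j-2}\, y_{3j-1}\, y_{3j}) = \sum_J y^J,
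	\]
	where $J$ runs over all unions of the \newterm{blocks} $\{3j-2, 3j-1, 3j\}$.

	\item \emph{Differentiation.} In characteristic two, the partial derivatives $\partial_j$ are well-defined commuting derivations of $E$ with $\partial_j^2 = 0$, and permanents equal determinants. The chain rule thus gives
	\[
		\partial_1 \cdots \partial_h\, \bar g = \sigma(D\Gamma), \qquad D \,\coloneqq\, \sum_{|I| = h} \Delta_I \prod_{l \in I} \partial_l,
	\]
	where $\Delta_I$ is the minor of $M$ on the rows $I$ and the first $h$ columns. Call $I$ a \newterm{basis} if $\Delta_I \ne 0$. Bases exist since $M$ is invertible. They have the usual exchange property, being the sets of rows that form a basis of $\F_2^h$ after truncation to the first $h$ columns.

	\item \emph{The polynomial $D\Gamma$ has a nonzero term of degree $e \le 2h$.} Choose a basis $I$ that meets as many blocks as possible, and let $J$ be the union of the blocks that it meets. Then $e \coloneqq |J \setminus I| \le 3h - h$. The coefficient of $y^{J \setminus I}$ in $D\Gamma$ is the sum of $\Delta_{I'}$ over all $h$-element sets $I'$ for which there is a union of blocks $J' \supseteq I'$ with $J' \setminus I' = J \setminus I$. We claim that $I$ is the only basis among these.

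	Suppose that $I' \neq I$ is another one. A block meeting $J \setminus I$ lies in both $J$ and $J'$, so $I$ and $I'$ agree on it. On any other block, $I$ agrees with $J$ and $I'$ agrees with $J'$. Therefore $I \setminus I'$ and $I' \setminus I$ are unions of blocks. By the exchange property, there are $l \in I \setminus I'$ and $l' \in I' \setminus I$ such that $(I \setminus \{l\}) \cup \{l'\}$ is a basis. It still meets every block met by $I$, and it also meets the block of $l'$. This contradicts the choice of $I$.

	\item \emph{Conclusion.} As $\sigma$ is bijective and preserves degrees, $\partial_1 \cdots \partial_h\, \bar g$ also has a nonzero term of degree $e$. So with $[h] \coloneqq \{1,\ldots,h\}$, there is a set $B$ of size $e$, disjoint from $[h]$, such that
	\[
		v(g_{[h] \cup B}) = \frac{h + e}{3}.
	\]
	Setting $x_j = 1$ in~\eqref{hadamard} leaves $-g'/(1+i)$. Applying this $h$ times,
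	\[
		f(1,\ldots,1,x_{h+1},\ldots,x_N) = \frac{(-1)^h}{(1+i)^h} \sum_{A \cap [h] = \emptyset} g_{[h] \cup A}\, x^A.
	\]
	Setting variables equal to $1$ does not decrease $w_{1/4}$, so the term $A = B$ shows that
	\[
		w_{1/4}(f) \,\le\, -\frac{h}{2} + \frac{h+e}{3} - \frac{e}{4} \,=\, \frac{e - 2h}{12} \,\le\, 0. \qedhere
	\]
\end{itemize}
\end{proof}

We can now put the three norms together.

\begin{prop}\label{key}
Let $\psi$ be a vector on $N$ qubits, and suppose that $f = \Pi_{\Stab(f)} \psi$ encodes $\gamma^{\otimes n}$. Then
\begin{equation}\label{key_ineq}
	4n \,\le\, \frac{3N}{2} + 2\,w_{1/2}(f) - 2\,w'(\psi).
\end{equation}
\end{prop}

\begin{proof}
Let $r_X$ and $r_Z$ be the ranks of $\Stab(f)$. Lemma~\ref{normal}, Proposition~\ref{ccz_defect} and the additivity of the defect give
\[
	\kappa(f) \,\ge\, r_X + n.
\]
On the other hand, Lemmas~\ref{midpoint} and~\ref{projection} give
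\begin{align*}
	\kappa(f) &\,\le\, \frac{N}{2} + 2\,w_{1/2}(f) - 2\,w'(f)\\
	&\,\le\, \frac{N}{2} + 2\,w_{1/2}(f) - 2\,w'(\psi) + r_Z + 2r_X.
\end{align*}
Now compare the two estimates and use $r_X + r_Z = N - 3n$.
\end{proof}

\begin{prop}\label{four}
Let $\xi$ be any pure state on $q \ge 0$ qubits. If $\ket{T}^{\otimes m} \otimes \xi \to \ket{\CCZ}^{\otimes n}$, then
\[
	4n \,\le\, m + 2q.
\]
\end{prop}

\begin{proof}
Put $\psi \coloneqq \tau^{\otimes m} \otimes \xi$. By Lemma~\ref{branches}\ref{all_branches}, it is a sum of vectors $f$ to which Proposition~\ref{key} applies. By the ultrametric inequality, one of them has $w_{1/2}(f) \le w_{1/2}(\psi)$. For this one, \eqref{key_ineq} becomes
\[
	4n \,\le\, \frac{3(m+q)}{2} + 2\big( w_{1/2}(\psi) - w'(\psi) \big).
\]
The difference $w_{1/2} - w'$ is additive under tensor products. On $\tau$ it equals $-\frac14$. On $\xi$ it is at most $q/4$, because $U^{-1}$ multiplies by $q$ functions $\tau_j^{-1}$, each of which has $w_{1/2} = -\frac14$. The right-hand side is thus at most $\frac32(m+q) + \frac12(q - m) = m + 2q$.
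\end{proof}

\section{The height of a state}
\label{sec_height}

Let $K \coloneqq \Q(\zeta)$. Its ring of integers $\cO \coloneqq \Z[\zeta]$ is a principal ideal domain, in which $\zeta - 1$ generates the only prime above $2$. We write $\lambda \mapsto \lambda^\bullet$ for the automorphism of $K$ with $\zeta^\bullet = -\zeta$, and apply it to functions pointwise. It fixes $i$, so it commutes with the action of $\Cl_N$. The field norm is $\Nm(\lambda) = |\lambda|^2 |\lambda^\bullet|^2$. We normalize the Euclidean norm as $\|f\|^2 \coloneqq 2^{-N} \sum_x |f(x)|^2$.

The \newterm{Barnes--Wall lattice} over $\cO$ is
\[
	L_N \,\coloneqq\, \bigoplus_A \cO\, (1+i)^{|A|} x^A \,=\, \big\{ f : \{0,1\}^N \to \cO[\tfrac12] \;\big|\; w_{1/2}(f) \ge 0 \big\}.
\]
Its relation to the Clifford group is well known~\cite{NRS,KSch}. All we need is that by Lemma~\ref{invariance}, it is mapped into itself by $\Cl_N$ and by $(1 + P)/(1+i)$ for every Hermitian Pauli operator $P$. A vector in $L_N$ is \newterm{primitive} if its coordinates in the above basis generate the unit ideal.

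\begin{defn}
The \newterm{height} of a nonzero $K$-valued function $f$ is
\[
	\hgt(f) \,\coloneqq\, \|f_0\|^2\, \|f_0^\bullet\|^2,
\]
where $f_0$ is a primitive vector in $L_N \cap Kf$.
\end{defn}

We have $L_N \cap Kf = \cO f_0$, and the norm of a nonzero element of $\cO$ is a positive integer. So $\hgt(f)$ is the minimum of $\|g\|^2 \|g^\bullet\|^2$ over all nonzero $g \in L_N \cap Kf$, and in particular it is well-defined and Clifford invariant. A tensor product of primitive vectors is primitive, as one sees by reducing modulo each prime, so the height is multiplicative. The primitive vectors $(1+i)(1-x)$, $\frac{1+i}{\zeta-1}\tau$ and $(1+i)\gamma$ give
\begin{equation}\label{heights}
	\hgt(\ket{0}) = 1, \qquad \hgt(\tau) = 2, \qquad \hgt(\gamma) = 4.
\end{equation}

For vectors over $\Q(i)$, the height is the square of the Barnes--Wall norm of Kalra and Sinha, who proved that this norm does not increase on average under Pauli measurements~\cite{KS}. The field $\Q(i)$ excludes $\ket{T}$, but it suffices to run their argument for $f$ and $f^\bullet$ simultaneously.

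\begin{prop}\label{height_monotone}
If $\psi$ and $\varphi$ are $K$-valued and $\psi \to \varphi$, then $\hgt(\varphi) \le \hgt(\psi)$.
\end{prop}

\begin{proof}
Appending $\ket{0}$ and applying Clifford gates do not change the height. It is therefore enough to show that every measurement has an outcome of nonzero probability for which the height does not increase. Following such outcomes leads to a leaf, where the state is $\varphi \otimes \ket{0 \cdots 0}$.

Let $f$ be primitive, and let $P$ be the measured operator. The possible results are
\[
	f_\pm \,\coloneqq\, \frac{1 \pm P}{1+i}\, f \,\in\, L_N.
\]
If one of them is zero, then the measurement does not change the state. Otherwise, we use $\|f_+\|^2 + \|f_-\|^2 = 2\|f\|^2$ and the same identity for $f^\bullet$. The inequality of arithmetic and geometric means gives
\[
	\hgt(f_+) \hgt(f_-) \,\le\, \|f_+\|^2 \|f_-\|^2\, \|f_+^\bullet\|^2 \|f_-^\bullet\|^2 \,\le\, \|f\|^4 \|f^\bullet\|^4 \,=\, \hgt(f)^2,
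\]
so that one of the two outcomes is as required.
\end{proof}

The height also provides a substitute for the choice of branch in Proposition~\ref{four} when postselection is allowed.

\begin{prop}\label{post}
If a stabilizer protocol turns $\ket{T}^{\otimes m}$ into $\ket{\CCZ}^{\otimes n}$ on some branch of nonzero probability, then $m \ge 10n/3$.
\end{prop}

\begin{proof}
Lemma~\ref{branches}\ref{one_branch} provides $f = \Pi_{\Stab(f)} \tau^{\otimes m}$ encoding $\gamma^{\otimes n}$. Then $\hgt(f) = 4^n$, and $f$ takes values in $\cO[\frac12]$. Write $f = \lambda f_0$ with $f_0$ primitive, so that $\lambda \in \cO[\frac12]$ and $v(\lambda) = w_{1/2}(f)$. Since $\lambda$ is $(\zeta - 1)^{4v(\lambda)}$ times a nonzero element of $\cO$, and $\Nm(\zeta - 1) = 2$,
\[
	2^{4 v(\lambda)}\, 4^n \,\le\, \Nm(\lambda) \hgt(f) \,=\, \|f\|^2 \|f^\bullet\|^2 \,\le\, 1.
\]
The last step holds because $f$ and $f^\bullet$ are orthogonal projections of unit vectors. Hence $w_{1/2}(f) \le -n/2$. As $w'(\tau^{\otimes m}) = 0$, inequality~\eqref{key_ineq} gives $4n \le 3m/2 - n$.
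\end{proof}

\section{Proof of Theorem~\ref{main}}
\label{sec_proof}

The height is only defined over $K$, so we first have to reduce an arbitrary catalyst to one over $K$.

\begin{lem}\label{catalyst}
Let $\psi$ and $\varphi$ be nonzero $K$-valued vectors, and suppose that $\psi \otimes \eta \to \varphi \otimes \eta$ for some pure or mixed state $\eta$. Then there is a nonzero $K$-valued vector $\xi$ with
\[
	\psi^{\otimes k} \otimes \xi \,\to\, \varphi^{\otimes k} \qquad \forall k \ge 1.
\]
\end{lem}

\begin{proof}
Using the catalyst $k$ times and then discarding it gives $\psi^{\otimes k} \otimes \eta \to \varphi^{\otimes k}$. For each $k$, fix such a protocol in the simplified form of Section~\ref{sec_back}. Each of its branches acts by a linear map $V$ with entries in $\Q(i)$. The protocol turns $\psi^{\otimes k} \otimes \xi$ into $\varphi^{\otimes k}$ precisely if
\[
	V(\psi^{\otimes k} \otimes \xi) \,\in\, \C\, \varphi^{\otimes k} \otimes \ket{0 \cdots 0}
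\]
for all branches. Taken over all $k$, these conditions form a homogeneous linear system for $\xi$ with coefficients in $K$. Every vector in the range of the density operator $\eta$ solves it, since the output is pure. A linear system over $K$ with a nonzero complex solution also has a nonzero solution over $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume~\ref{main_ineq}. If $d \ge b$, then~\eqref{ineq4} says that $a - c \ge 4(d - b)$, and we apply the first conversion in~\eqref{known} $d - b$ times. If $d < b$, then~\eqref{ineq2} says that $c - a \le 2(b - d)$, and we apply the second one $b - d$ times with the help of one borrowed $T$ state. After discarding any surplus, we obtain~\ref{main_cat} with $\eta = \ket{T}$. Reusing the catalyst gives~\ref{main_asymp} with $m_k = 1$.

Now assume~\ref{main_cat} or~\ref{main_asymp}. In either case, there are $m_k = o(k)$ and a nonzero $K$-valued vector $\xi$ on some number $q \ge 0$ of qubits such that
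\begin{equation}\label{both}
	\psi^{\otimes k} \otimes \ket{T}^{\otimes m_k} \otimes \xi \,\to\, \varphi^{\otimes k} \qquad \forall k \ge 1.
\end{equation}
Indeed, in the catalytic case this is Lemma~\ref{catalyst} with $m_k = 0$, and in the asymptotic case we take $q = 0$. We draw two conclusions from~\eqref{both}.
\begin{itemize}
	\item By Proposition~\ref{height_monotone} and~\eqref{heights},
	\[
		(c + 2d)\,k \,\le\, (a + 2b)\,k + m_k + \log_2 \hgt(\xi).
	\]
	\item Let $k$ be divisible by $4$. Using $\ket{T}^{\otimes 4} \to \ket{\CCZ}$ both before and after~\eqref{both}, we get
	\[
		\ket{T}^{\otimes ((a + 4b)k + m_k)} \otimes \xi \,\to\, \ket{\CCZ}^{\otimes (c + 4d)k/4}.
	\]
	By Proposition~\ref{four},
	\[
		(c + 4d)\,k \,\le\, (a + 4b)\,k + m_k + 2q.
	\]
\end{itemize}
Dividing by $k$ and letting $k \to \infty$ gives~\eqref{ineq2} and~\eqref{ineq4}.
\end{proof}

\section{The case of Toffoli layers and adders}
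\label{sec_gates}

By the \newterm{$T$-count} of a unitary, we mean the least $m$ such that some stabilizer protocol, supplied with $\ket{T}^{\otimes m}$, implements the unitary exactly on arbitrary inputs. By gate injection, this is also the least possible worst-case number of $T$ gates in a Clifford$+T$ circuit with ancillas, measurements and classical feedforward.

\begin{thm}\label{gates}
Let $n \ge 1$.
\begin{enumerate}[label=(\alph*)]
	\item\label{layer} A layer of $n$ Toffoli gates on disjoint qubits has $T$-count $4n$.
	\item\label{adder} The $n$-bit adder
	\[
		\ket{x}\ket{y} \,\longmapsto\, \ket{x}\ket{x + y \bmod 2^n}
	\]
	has $T$-count $4n - 4$.
\end{enumerate}
Neither value decreases if the protocol may borrow an arbitrary catalyst.
\end{thm}

\begin{proof}
The upper bounds are the circuits of Jones~\cite{jones} and Gidney~\cite{gidney}. By Theorem~\ref{main}, the lower bounds follow once we show that the two unitaries, together with stabilizer operations, produce $n$ and $n-1$ copies of $\ket{\CCZ}$, respectively.

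For~\ref{layer}, a Toffoli gate applied to $\ket{+}\ket{+}\ket{0}$ gives
\begin{equation}\label{toffoli_state}
	\sum_{x,y \in \{0,1\}} \ket{x}\ket{y}\ket{xy},
\end{equation}
which a Hadamard gate on the last qubit turns into $\ket{\CCZ}$.

For~\ref{adder}, prepare the stabilizer state $\sum_{x,y} \ket{x}\ket{y}\ket{y}$ on three $n$-qubit registers, and add the first register to the third. With bits indexed by $0 \le j < n$, the third register then holds the bits $x_j \oplus y_j \oplus c_j$. Here the carries are given by $c_0 = 0$ and by letting $c_{j+1}$ be the majority of $x_j$, $y_j$ and $c_j$. As in the ripple-carry circuits of~\cite{CDKM,gidney}, we write this recursion as
\[
	c_{j+1} \oplus c_j = x'_j\, y'_j, \qquad x'_j \coloneqq x_j \oplus c_j, \qquad y'_j \coloneqq y_j \oplus c_j.
\]
Using only $\CNOT$ gates, we first replace the third register by the carries. We then replace $x_j$ and $y_j$ by $x'_j$ and $y'_j$, and finally $c_{j+1}$ by $c_{j+1} \oplus c_j$ in order of decreasing $j$. The map $(x,y) \mapsto (x',y')$ is bijective, since $c_j$ depends only on bits of lower index. The resulting state is therefore
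\[
	\sum_{x',y'} \ket{x'}\,\ket{y'}\,\ket{0,\; x'_0 y'_0,\; \ldots,\; x'_{n-2}\, y'_{n-2}}.
\]
Up to the order of the qubits, this consists of $n-1$ copies of~\eqref{toffoli_state} together with $\ket{+}\ket{+}\ket{0}$.
\end{proof}

\begin{rem}
For the adder with unrestricted measurements, the lower bound given in~\cite{BCHK} is $n+1$. It rests on Gidney's observation that an adder can produce a multiply controlled $Z$ state~\cite{gidneyblog}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BGM}
L.~Balada Gaggioli and J.~Mare\v{c}ek.
The limits of magic-state distillation.
arXiv:2610.31115, 2026.

\bibitem{BCHK}
M.~Beverland, E.~Campbell, M.~Howard and V.~Kliuchnikov.
Lower bounds on the non-Clifford resources for quantum computations.
\emph{Quantum Sci. Technol.} 5:035009, 2020. arXiv:1904.01124.

\bibitem{BM}
S.~Bravyi and D.~Maslov.
Hadamard-free circuits expose the structure of the Clifford group.
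\emph{IEEE Trans. Inform. Theory} 67(7):4546--4563, 2021.

\bibitem{BSS}
S.~Bravyi, G.~Smith and J.~A. Smolin.
Trading classical and quantum computational resources.
\emph{Phys. Rev. X} 6:021043, 2016.

\bibitem{CDKM}
S.~A. Cuccaro, T.~G. Draper, S.~A. Kutin and D.~P. Moulton.
A new quantum ripple-carry addition circuit.
arXiv:quant-ph/0410184, 2004.

\bibitem{gidney}
C.~Gidney.
Halving the cost of quantum addition.
\emph{Quantum} 2:74, 2018. arXiv:1709.06648.

\bibitem{gidneyblog}
C.~Gidney.
Producing an $N+1$ qubit CCZ state with an $N$ qubit adder.
\url{https://algassert.com/post/1906}, 2019.

\bibitem{GF}
C.~Gidney and A.~G. Fowler.
Efficient magic state factories with a catalyzed $\ket{\CCZ}$ to $2\ket{T}$ transformation.
\emph{Quantum} 3:135, 2019. arXiv:1812.01238.

\bibitem{jones}
C.~Jones.
Low-overhead constructions for the fault-tolerant Toffoli gate.
\emph{Phys. Rev. A} 87:022328, 2013.

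\bibitem{KS}
A.~R. Kalra and P.~Sinha.
Stabilizer ranks, Barnes Wall lattices and magic monotones.
arXiv:2503.04101, 2025.

\bibitem{KSch}
V.~Kliuchnikov and S.~Sch\"onnenbeck.
Stabilizer operators and Barnes--Wall lattices.
arXiv:2404.17677, 2024.

\bibitem{LB}
L.~Leone and L.~Bittel.
Stabilizer entropies are monotones for magic-state resource theory.
\emph{Phys. Rev. A} 110:L040403, 2024. arXiv:2404.11652.

\bibitem{mazumder}
A.~R. Mazumder.
Exact $T$-counts of CCZ layers from an isotropy bound.
arXiv:2610.01024, 2026.

\bibitem{NRS}
G.~Nebe, E.~M. Rains and N.~J.~A. Sloane.
The invariants of the Clifford groups.
\emph{Des. Codes Cryptogr.} 24:99--122, 2001.

\bibitem{zhu}
C.~Zhu, Y.-A. Chen, Z.~Liu, Z.~Yu, Z.~Shen and X.~Wang.
Amortized stabilizer R\'enyi entropy of quantum dynamics.
arXiv:2409.06659, 2024.

\end{thebibliography}

\end{document}
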